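\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\good}{\mathit{good}}
\newcommand{\bad}{\mathit{bad}}
\newcommand{\upd}{\mathit{update}}
\newcommand{\seek}{\mathit{seek}}
\newcommand{\open}{\mathit{open}}
\newcommand{\init}{\mathsf{init}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\row}{\mathit{row}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\title{Rabin Complementation and the Cost of Containment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
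Containment between automata on infinite objects is decided by complementing
one of them, explicitly or implicitly. B\"uchi, parity, and Streett tree
automata have complements of singly exponential size. For Rabin tree automata
the known constructions are doubly exponential, while the known lower bounds
are singly exponential in the size of the automaton. Moreover, a lower bound on
complements says nothing about algorithms that do not build them.

We prove that a Rabin tree automaton with $2k+8$ states and $k$ pairs can
require $2^{k!}$ states to complement, and that containment of Rabin tree
automata is 2EXPTIME-complete. The first bound is an instance of a general one:
complementation is exponential in the memory needed to play against the
acceptance condition. On words, alternating Rabin automata suffer the same
blow-up, and their containment problem is EXPSPACE-complete. A related argument
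shows that B\"uchi containment and size-change termination have nondeterministic
space complexity $\Theta(n\log n)$, which is the bound given by the rank-based
construction. All of these results are unconditional.
\end{abstract}

\section{Introduction}

Verifying a program against an automaton amounts to checking that one language
is contained in another. The general algorithms for this task search a
complement of the specification, whether or not they write it down, and so the
size of complements has been studied closely. For B\"uchi word automata with $n$
states, the Ramsey-based construction yields $2^{O(n^2)}$ states
\cite{Buc62,SVW87}. Safra's construction and the rank-based construction yield
$2^{O(n\log n)}$ \cite{Saf88,KV01}, and Michel proved that
$2^{\Omega(n\log n)}$ are needed \cite{Mic88}.

Fogarty and Vardi \cite{FV12} found these constructions at work in termination
analysis. They identified the algorithm of Lee, Jones, and Ben-Amram for
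size-change termination (SCT) \cite{LJB01} as a special case of a Ramsey-based
containment test. They also showed that the rank-based bound drops to $2^{O(n)}$
on reverse-deterministic problems. Their comparison raises a question that
counting states cannot answer: does the cost of complementation belong to the
containment problem, or only to the known methods? The classical hardness proofs
\cite{MS72,SVW87,LJB01} store just $O(n)$ bits in $n$ states, and so fall short
of the exponent $n\log n$.

On infinite trees a wider gap remains, and it concerns the size of the
complement itself. Closure under complement is the central step in Rabin's
decidability theorem \cite{Rab69}. For Streett tree automata, and hence for
B\"uchi and parity tree automata, it costs one exponential \cite{Kla94,MS95},
because the player who disputes acceptance needs no memory. Against a Rabin
condition that player may need memory factorial in the number of pairs
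\cite{DJW97}. The known constructions take subsets of this memory and are doubly
exponential. Nondeterministic word automata escape the second exponential by
guessing a pair in advance. The lower bounds we know of for trees are inherited
from simpler settings. With $k$ pairs, $2^{\Omega(nk\log n)}$ states are needed
already on words \cite{CZL09}, and containment is EXPTIME-hard already on finite
trees \cite{Sei90}. A blow-up doubly exponential in the size of the automaton
was known for conditions written as arbitrary Boolean formulas \cite{SV89}.

We show that the second exponential is necessary for Rabin automata, and that
for both B\"uchi and Rabin automata every containment algorithm pays the cost of
complementation. After Section~\ref{sec:prelim} fixes notation,
Section~\ref{sec:memory} shows how an acceptance condition can hold a value that
is stored in no state. Section~\ref{sec:compl} derives a lower bound of $2^{k!}$
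states for complementing Rabin tree automata with $k$ pairs. It also determines,
up to a polynomial in the exponent, the cost of complementation for every
condition that rejects colorless runs. Section~\ref{sec:contain} turns to
algorithms. It proves tight bounds for B\"uchi containment, SCT, and synthesis,
and shows that containment of Rabin tree automata is 2EXPTIME-complete.
Table~\ref{tab:results} collects the main bounds.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|}
\hline
Automata & States of a complement & Containment\\
\hline
B\"uchi, on words & $2^{\Theta(n\log n)}$ (known) & nondet.\ space $\Theta(n\log n)$\\
Alternating Rabin, on words & $2^{2^{\Theta(n\log n)}}$ & space $2^{\Theta(n\log n)}$\\
Rabin, on trees & $2^{2^{\Theta(n\log n)}}$ & time $2^{2^{\Theta(n\log n)}}$\\
\hline
\end{tabular}
\caption{Automata with $n$ states and at most $n$ pairs and letters. The upper
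bounds are classical. In the last column, the lower bound means that $O$ cannot
be replaced by $o$.}\label{tab:results}
\end{table}

\section{Preliminaries}\label{sec:prelim}

We recall the automata we use and the upper bounds that our results match.

\subsection{Automata on Words and Trees}

An \emph{acceptance condition} is a family $\F$ of subsets of a finite set $C$
of colors. Each state of an automaton carries a set of colors, possibly empty.
The \emph{limit} of an infinite sequence of color sets consists of the colors
that lie in infinitely many of them. A sequence of states is \emph{accepting} if
the limit of its color sets is in $\F$. The B\"uchi condition asks for one color
to recur. The \emph{Rabin condition with $k$ pairs} has colors $g_i,b_i$ for $k$
indices $i$, and
\[
\F=\{X \mid g_i\in X\text{ and }b_i\notin X\text{ for some }i\}.
\]
Its complement is the Streett condition.

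A \emph{tree} over $\Sigma$ is a map $t:\{0,1\}^*\to\Sigma$. Each node counts as
its own descendant. A path $x_0x_1\ldots$ with $x_{i+1}=x_id_i$ is read as the
word $(t(x_0),d_0)(t(x_1),d_1)\ldots$ over $\Sigma\times\{0,1\}$. The
\emph{uniform tree} $t_w$ of a word $w=w_0w_1\ldots$ has the label $w_i$ at every
node of depth $i$.

A \emph{tree automaton} has states $Q$, initial states $Q^{in}$, and transitions
$\Delta\subseteq Q\times\Sigma\times Q\times Q$. A \emph{run} on $t$ is a map
$r:\{0,1\}^*\to Q$ with $r(\epsilon)\in Q^{in}$ and
$(r(x),t(x),r(x0),r(x1))\in\Delta$ for every $x$. The run is accepting if all
its paths are. An automaton is \emph{universal} if it accepts every input. Given
a B\"uchi word automaton $\B$ over $\Sigma\times\{0,1\}$, let $\exists\B$ be the
B\"uchi tree automaton that guesses a path and runs $\B$ on it. It has one extra
state, an accepting sink that it sends off the path.

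In an \emph{alternating} word automaton, the transition from $q$ on $a$ is a
positive Boolean formula over $Q$. A run is a tree of states in which the
children of each node satisfy its formula, and all infinite branches must be
accepting. A tree automaton $\A$ gives an alternating word automaton $\A^\flat$
with the same states and colors and the formulas
$\bigvee_{(q,a,q_0,q_1)\in\Delta}(q_0\wedge q_1)$. By choosing a satisfied
disjunct at each node of a run, one sees that $\A^\flat$ accepts $w$ iff $\A$
accepts $t_w$.

Automata are nondeterministic unless called alternating. A \emph{complement} of
an automaton is a nondeterministic automaton for the complementary language. It
may use any acceptance condition.

\subsection{Complementation and Memory}

The latest appearance record \cite{GH82,Zie98} turns an $n$-state tree automaton
or alternating word automaton into a parity automaton of the same kind with
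$2^{O(n\log n)}$ states. A parity automaton of either kind with $N$ states has a
complement with $2^{N^{O(1)}}$ states. Its containment problem is in EXPTIME for
trees and in PSPACE for words \cite{EJ88,MS95,DK08}. Composing these facts gives
the following.

\begin{lem}\label{lem:rabinupper}
Rabin tree automata and alternating Rabin word automata with $n$ states have
complements with $2^{2^{O(n\log n)}}$ states. Containment is in 2EXPTIME for the
former and in EXPSPACE for the latter. With at most $n$ pairs and letters, it
takes time $2^{2^{O(n\log n)}}$ and space $2^{O(n\log n)}$, respectively.
\end{lem}

A finer bound depends on the condition. The \emph{Zielonka tree} of $\F$
\cite{Zie98} has its root labeled $C$. A node is \emph{accepting} if its label is
in $\F$, and \emph{rejecting} otherwise. The children of a node labeled $X$ are
labeled by the maximal subsets of $X$ of the opposite kind. Give each leaf the
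value $1$, each rejecting inner node the sum of its children's values, and each
accepting inner node their maximum. The value of the root is the \emph{memory
number} $\mu(\F)$. It is the least number of memory states that always suffices
for a winning player whose goal is a limit outside $\F$ \cite{DJW97}. The next
lemma combines known constructions.

\begin{lem}\label{lem:generalupper}
A tree automaton with $n$ states and condition $\F$ has a complement with
$2^{(n\mu(\F))^{O(1)}}$ states.
\end{lem}
\begin{proof}
A tree is rejected iff Pathfinder wins the usual game, in which Automaton picks
transitions and Pathfinder picks directions. Pathfinder's goal is a Muller
language over the alphabet $Q$. It requires memory at most $\mu=\mu(\F)$, since
its games are also games for $\F$. A Muller language that requires memory at
most $\mu$ is recognized by a good-for-games Rabin automaton with at most $\mu$
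states and with colors on transitions \cite{CCL22}. Let Pathfinder pick the
transitions of this automaton as well. As it is good for games, the winner does
not change. Recording its last transition gives Pathfinder a Rabin goal over
$N=O(n\mu^2)$ states, so if he wins, he wins without memory \cite{Kla94}.

The complement guesses such a strategy node by node. A Streett word automaton
with $N$ states recognizes the paths along which the strategy loses some play.
It has a deterministic equivalent with $2^{O(N^2\log N)}$ states, regardless of
its number of pairs \cite{CZ12,TWD20}. The complement runs this deterministic
automaton on all paths and requires it to reject.
\end{proof}

\subsection{Size-Change Termination and Synthesis}

An SCT problem consists of functions, their parameters, and call sites. Each
call site has a graph whose arcs lead from parameters of the caller to
parameters of the callee and are labeled $0$ or $1$. The problem is
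\emph{terminating} if every infinite call sequence has a thread of arcs with
infinitely many $1$'s. The thread may start at any call. The problem is
\emph{reverse-deterministic} if no graph has two arcs entering the same
parameter.

The \emph{synthesis problem} takes a B\"uchi automaton over
$\Sigma\times\{0,1\}$, which describes forbidden behaviors, and asks whether
there is a tree none of whose paths is accepted. This is realizability for
universal co-B\"uchi specifications \cite{KV05}.

\begin{lem}\label{lem:buchiupper}
Let $N$ be the length of the input.
\begin{enumerate}[\em(1)]
\item Containment in an $n$-state B\"uchi automaton, and SCT with at most $n$
parameters per function, are decidable in nondeterministic space
$O(n\log n+\log N)$.
\item For reverse-deterministic SCT, nondeterministic space $O(n+\log N)$
suffices.
\item Synthesis is decidable in time $2^{O(n\log n)}N^{O(1)}$.
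\end{enumerate}
\end{lem}

For (1), guess a lasso in the product with the rank-based complement
\cite{KV01}, and use closure of nondeterministic space under complement
\cite{Imm88}. SCT reduces to containment in an automaton with $2n+1$ states
\cite[Section~4.1]{FV12}. For (2), ranks up to $2$ suffice
\cite[Section~5.1]{FV12}. For (3), determinize to a parity automaton with
$2^{O(n\log n)}$ states and $O(n)$ priorities \cite{Pit07}. Parity games with
logarithmically many priorities are solvable in polynomial time \cite{CJKLS17}.

\section{Acceptance Conditions as Memory}\label{sec:memory}

Suppose that an automaton looks for a fault in its input, and that recognizing a
fault requires comparing two distant values. Carrying the first value in the
state is expensive. If faults keep occurring, however, then faults with one
particular value keep occurring, and a run can use that value every time. We
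arrange for the acceptance condition to punish runs that do not. The value then
need not be carried at all.

\subsection{Probes}

A \emph{probe} $\PP$ is a nondeterministic automaton on finite words over
$\Sigma\times\{0,1\}$. We write $P$ for its set of states. A \emph{trace} of
$\PP$ in a tree is a finite downward path, starting at any node, together with
an accepting run of $\PP$ on that path.

A set of nodes is \emph{dense below} $z$ if every descendant of $z$ has a
descendant in the set. It is \emph{somewhere dense} if it is dense below some
node.

\begin{lem}\label{lem:dense}
If a finite union of sets of nodes is somewhere dense, then so is one of the
sets.
\end{lem}
\begin{proof}
Let $X\cup Y$ be dense below $z$. If $X$ is not dense below $z$, then some
descendant $z'$ of $z$ has no descendant in $X$, and $Y$ is dense below $z'$.
The general case follows by induction.
\end{proof}

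\subsection{Holding a Value with a B\"uchi Condition}

A \emph{comparison probe} over a finite set $V$ gives each initial state an
\emph{entry value} in $V$ and each final state an \emph{exit value} in $V$. A
trace \emph{disagrees} if its entry and exit values differ. We regard an
ordinary probe as a comparison probe with entry value $0$ and exit value $1$, so
that all its traces disagree. Remembering the entry value would take
$|P|\cdot|V|$ states. The next lemma replaces this product by a sum. Like
Michel's automaton \cite{Mic88}, it relies on the fact that a finite order has
no infinite descent.

\begin{lem}\label{lem:compare}
For every comparison probe $\PP$ there is a B\"uchi word automaton $\B_\PP$ with
$2|P|+4|V|$ states, all initial, that accepts a path iff disagreeing traces along
it start at infinitely many positions. If the starting nodes of disagreeing
traces are somewhere dense in a tree, then $\B_\PP$ accepts some path of the
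tree.
\end{lem}
\begin{proof}
Fix a linear order on $V$, and say that a trace \emph{rises} if its entry value
is below its exit value. For each $v\in V$, add to $\PP$ a waiting state $w_v$
and a state $a_v$. Only the states $a_v$ carry the B\"uchi color. On every
letter, add the transitions
\begin{itemize}
\item from $w_v$ and from $a_v$ to $w_v$;
\item from $w_v$ to each initial state of $\PP$ with entry value $v$;
\item from each final state of $\PP$ with exit value $v'$ to each $a_v$ with
$v<v'$.
\end{itemize}
If rising traces start at infinitely many positions, then infinitely many of
them share an entry value $v$. A run can wait in $w_v$, follow such a trace,
return through $a_v$, and repeat. Conversely, let an accepting run visit
$a_{v_1},a_{v_2},\ldots$ in turn. Since $V$ is finite, $v_i\le v_{i+1}$ for
infinitely many $i$. Between these two visits the run follows a trace with entry
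value $v_i$ and exit value above $v_{i+1}$, and this trace rises.

Let $\B_\PP$ be the disjoint union of this automaton and the one for the
reversed order. For the last claim, build a path by repeatedly descending to the
start of a disagreeing trace and following that trace.
\end{proof}

\subsection{Key Systems}

Richer conditions can hold far larger values. Call a condition $\F$ \emph{live}
if $\F\neq\emptyset$ and $\emptyset\notin\F$. Rabin conditions are live. Any
nonempty condition becomes live if we require one additional color to recur.

\begin{defi}
A \emph{key system} for $\F$ is a nonempty finite set of \emph{keys}. Each key
$\pi$ has two families $\good(\pi)$ and $\bad(\pi)$ of subsets of $C$, and a key
$\upd(\pi,Y)$ is given for each $Y\in\bad(\pi)$. We require the following.
\begin{enumerate}[(K1)]
\item Every union of one or more members of $\good(\pi)$ is in $\F$.
\item If $\pi\neq\pi'$, then $\good(\pi')\cap\bad(\pi)\neq\emptyset$.
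\item If $Y_i\in\bad(\pi_i)$ and $\pi_{i+1}=\upd(\pi_i,Y_i)$ for all $i\geq0$,
then the limit of $Y_0,Y_1,\ldots$ is not in $\F$.
\end{enumerate}
\end{defi}

Emerson and Jutla \cite{EJ88} used Rabin pairs to commit a player to a truth
assignment. Casares et al.\ \cite{CPPST24} used them to commit a player to a
linear order, and we adopt that encoding. The update is the familiar appearance
record.

\begin{lem}\label{lem:orders}
The Rabin condition with $k$ pairs has a key system whose keys are the $k!$
linear orders $\pi$ of the indices, with
\[
\good(\pi)=\{\{g_i,b_j\}\mid i<_\pi j\},\qquad
\bad(\pi)=\{\{g_i,b_j\}\mid j<_\pi i\}.
\]
\end{lem}
\begin{proof}
For (K1), take the $\pi$-least $i$ such that $g_i$ is in the union. Then $b_i$ is
not in the union, as it would bring with it some $g_{i'}$ with $i'<_\pi i$.
Property (K2) holds because distinct orders differ on a pair of indices. Let
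$\upd(\pi,\{g_i,b_j\})$ move $j$ to the end of $\pi$. For (K3), suppose that
$b_i$ occurs finitely often. After its last occurrence, no index ever moves from
behind $i$ to ahead of $i$, while each occurrence of $g_i$ moves an index from
ahead of $i$ to behind it. So $g_i$ also occurs finitely often.
\end{proof}

For a general condition we use the subtree of the Zielonka tree that underlies
the memory lower bound of \cite{DJW97}.

\begin{lem}\label{lem:branches}
Every live condition $\F$ has a key system with $\mu(\F)$ keys.
\end{lem}
\begin{proof}
Prune the Zielonka tree so that each accepting inner node keeps only one child,
of maximum value. The pruned tree has $\mu(\F)$ leaves, and these are the keys.
Let $\good(\pi)$ consist of the labels of accepting nodes on the branch to $\pi$.
Let $\bad(\pi)$ consist of the labels of siblings, in the pruned tree, of nodes
on that branch. The labels on a branch form a chain, which gives (K1). Two
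branches part at a rejecting node, whose children are accepting, which gives
(K2).

For $Y\in\bad(\pi)$, choose a sibling as above with label $Y$, and let
$\upd(\pi,Y)$ be any leaf below it. Call the parent of this sibling the
\emph{pivot} of the update. In an infinite sequence of updates, let $u$ be a node
of least depth that is the pivot infinitely often. From some point on, the keys
stay below $u$ and all pivots are descendants of $u$. Thus the limit is contained
in the label of $u$. From that point on, consecutive updates with pivot $u$ choose
different children of $u$, so the limit contains the labels of two children of
$u$. These are distinct maximal accepting subsets of the label of $u$. The limit
is therefore not in $\F$, which gives (K3).
\end{proof}

\subsection{Holding a Key on a Tree}

Let $\Sigma$ contain $C$ and two delimiters $\lhd$ and $\rhd$. For
$Y\subseteq C$, let $\code Y$ be the word ${\lhd}\,c_1\cdots c_j\,{\rhd}$ that
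lists $Y$ in a fixed order. A node \emph{spells} $Y$ if the labels on every path
starting at that node begin with $\code Y$.

In a \emph{claiming probe}, some of the transitions that read $\lhd$ are
designated as \emph{claiming}. A trace \emph{claims} $Y$ if it takes a claiming
transition at a node that spells $Y$. A key $\pi$ \emph{supports} a trace if
every claiming transition of the trace is taken at a node that spells a member
of $\good(\pi)$. The key \emph{refutes} the trace if the trace claims a member of
$\bad(\pi)$.

The automaton below tries to exhibit one trace. At each claim, the branch that
leaves the trace displays the colors claimed, and on that branch the automaton
must start again.

\begin{defi}\label{def:AP}
Let $\F$ be live and let $\PP$ be a claiming probe. The tree automaton $\A_\PP$
has the states of $\PP$, a state $q_c$ for each $c\in C$, and three further states
$\seek$, $\open$, and $\top$. The initial state is $\seek$. The state $q_c$
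carries $\{c\}$, the state $\top$ carries a fixed member of $\F$, and the other
states carry no color. In rules (a)--(c), the second child receives $\top$
unless stated otherwise.
\begin{enumerate}[(a)]
\item On any letter, $\seek$ sends $\seek$ or an initial state of $\PP$ to a
child of its choice.
\item If $\PP$ has a transition from $p$ to $p'$ on $(a,d)$, then on $a$ the state
$p$ may send $p'$ to child $d$. If the transition is claiming, the second child
receives $\open$.
\item The state $\open$ and the states $q_{c'}$ send $q_c$ to child $0$ on a
letter $c\in C$, and send $\seek$ to child $0$ on the letter $\rhd$.
\item On any letter, $\top$ and the final states of $\PP$ may send $\top$ to both
children.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:key}
Fix a key system for a live condition $\F$, a claiming probe $\PP$, and a tree
$t$.
\begin{enumerate}[\em(1)]
\item If the starting nodes of traces supported by some key are somewhere dense
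in $t$, then $\A_\PP$ accepts $t$.
\item If every node labeled $\lhd$ spells some set, and every key refutes every
trace, then $\A_\PP$ rejects $t$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a claiming transition is taken at a node that spells $Y$. From the
child that receives $\open$, rule (c) leads along the leftmost path back to
$\seek$, showing exactly the colors of $Y$. We call this a \emph{detour} showing
$Y$.

(1) By Lemma~\ref{lem:dense}, there are a single key $\pi$ and a node $z$ such
that the starts of traces supported by $\pi$ are dense below $z$. Build a run as
follows. Guide $\seek$ from the root to a proper descendant of $z$ at which such
a trace starts, follow the trace, and finish with rule (d). Each detour returns
to $\seek$ at a descendant of $z$, and from there we repeat the procedure.

Every search and every trace is finite. So a path of this run either reaches
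$\top$, and is accepting, or completes infinitely many detours. In the second
case its limit is the union of the sets shown by infinitely many of these
detours. These sets belong to $\good(\pi)$, so the path is accepting by (K1).

(2) Given a run, we construct a rejecting path. We keep a current key $\pi$,
initially arbitrary. When the run claims a set $Y\in\bad(\pi)$, we take the detour
and replace $\pi$ by $\upd(\pi,Y)$. At any other claim we follow the state of
$\PP$. At all remaining nodes we follow the child that does not receive $\top$.

Such a child always exists. Otherwise the run would apply rule (d) to a final
state of $\PP$ on our path. The part of the path since it last entered $\PP$ would
then be a trace. Along this trace $\pi$ did not change and no member of
$\bad(\pi)$ was claimed, which contradicts the assumption that $\pi$ refutes it.

Our path thus avoids $\top$ and sees colors only on detours. If it takes finitely
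many detours, its limit is $\emptyset\notin\F$. If it takes infinitely many, its
limit is outside $\F$ by (K3).
\end{proof}

\section{The Size of Complements}\label{sec:compl}

We now force a complement to remember one bit for every key. The proof is a
cut-and-paste argument in the tradition of \cite{Mic88,Yan08}. Here a single cut
is not enough, since Lemma~\ref{lem:key} needs a dense set of faults. We
therefore cut densely, and space the cuts so that every path remains accepting.

\begin{lem}\label{lem:fool}
Let $\F$ be a live condition over $C$ that has a key system with $m$ keys. There
is a tree automaton $\A$ with condition $\F$, $|C|+8$ states, and $|C|+6$ letters,
such that every complement of $\A$, and every complement of $\A^\flat$, has at
least $2^m$ states.
\end{lem}
\begin{proof}
Let $\Lambda=C\cup\{\lhd,\rhd\}$ and $\Sigma=\Lambda\cup\{+,-,\$,\#\}$. Let $\PP$
be the five-state probe that ignores directions, reads a word in
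\[
{+}\,\Lambda^*\,\$\ \ (\Sigma\setminus\{\#\})^*\ \ {-}\,\Lambda^*\,\$,
\]
and claims at every $\lhd$ in the two factors $\Lambda^*$. Put $\A=\A_\PP$.

\medskip\noindent\textbf{A rejected tree.}
For a key $\pi$, let $w_\pi$ be the concatenation of the words $\code Y$ with
$Y\in\good(\pi)$. For a set $A$ of keys, let $u_A$ consist of one \emph{block}
per key, in a fixed order: ${+}w_\pi\$$ if $\pi\in A$, and ${-}w_\pi\$$ if
$\pi\notin A$. All the words $u_A$ have the same length $\ell$. Let $W$ be the
concatenation of the words $\#u_Au_A$ over all $2^m$ sets $A$, and let $t$ be the
uniform tree of $W^\omega$.

A trace in $t$ reads blocks ${+}w_\sigma\$$ and ${-}w_\tau\$$ with no $\#$ between
them, so $\sigma\neq\tau$. It claims every member of
$\good(\sigma)\cup\good(\tau)$. Each key differs from $\sigma$ or from $\tau$, and
so refutes the trace by (K2). By Lemma~\ref{lem:key}(2), $\A$ rejects $t$.

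\medskip\noindent\textbf{Two sets that share a state.}
Suppose that $\D$ is a complement of $\A$ with fewer than $2^m$ states, and let
$r$ be an accepting run of $\D$ on $t$. The \emph{type} of a node $x$ is the pair
$(r(x),|x|\bmod|W|)$. Choose a node $z$ such that the set $T$ of types of its
descendants is minimal. Then every descendant of $z$ has descendants of all types
in $T$. Let $S$ be the set of states that occur in $T$. Some path through $z$
visits exactly the states of $S$ infinitely often. Hence every sequence with this
set of recurring states is accepting for $\D$.

Let $i_A$ be the position in $W$ at which the second copy of $u_A$ begins. For
each $A$, some type in $T$ has second component $i_A$. By counting, there are a
state $q$ and sets $A\neq A'$ with $(q,i_A),(q,i_{A'})\in T$. Name them so that
there is a key $\pi\in A\setminus A'$. Fix a descendant $y$ of $z$ of type
$(q,i_{A'})$.

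\medskip\noindent\textbf{Splicing.}
We define a map $\varphi$ from nodes to nodes, top down. It is the identity
except on the proper descendants of $z$. Each path from $z$ is divided into
\emph{segments}, the first of which starts at $z$. Let $x$ be a descendant of $z$
and let $d\in\{0,1\}$. The child $xd$ is a \emph{jump} if
\begin{itemize}
\item $\varphi(x)d$ has type $(q,i_A)$, and
\item the current segment, up to and including $x$, has at least $\ell$ nodes,
and $r\circ\varphi$ takes every value of $S$ on it.
\end{itemize}
If $xd$ is a jump, we put $\varphi(xd)=y$ and start a new segment at $xd$.
Otherwise we put $\varphi(xd)=\varphi(x)d$. Let $t'=t\circ\varphi$ and
$r'=r\circ\varphi$.

In both cases $r(\varphi(xd))=r(\varphi(x)d)$, so $r'$ is a run of $\D$ on $t'$.
On a path with finitely many jumps, $r'$ eventually follows a path of $r$. On a
path with infinitely many jumps, the set of recurring states is exactly $S$.
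Therefore $\D$ accepts $t'$.

\medskip\noindent\textbf{The automaton $\A$ also accepts $t'$.}
Every descendant $x$ of $z$ has a jump strictly below it. If not, then
$\varphi(xv)=\varphi(x)v$ for all $v$. But there is a path from $\varphi(x)$ that
sees all of $S$, continues for $\ell$ more steps, and then reaches a node of type
$(q,i_A)$. This path would produce a jump.

Applying this twice, we find a whole segment below $x$ that is followed by a
jump. In $t'$, the last $\ell$ nodes of this segment read $u_A$, and the next
$\ell$ nodes on any path through the jump read $u_{A'}$. The word $u_Au_{A'}$
contains ${+}w_\pi\$$, later contains ${-}w_\pi\$$, and has no $\#$. Jumps occur
only at the first letter of a block, so every node of $t'$ labeled $\lhd$ spells
the same set as its image in $t$. We have thus found a trace below $x$ that $\pi$
supports. By Lemma~\ref{lem:key}(1), $\A$ accepts $t'$, a contradiction.

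\medskip\noindent\textbf{Words.}
The automaton $\A^\flat$ rejects $W^\omega$. If $\D$ is a complement of
$\A^\flat$ with fewer than $2^m$ states, splice its accepting run in the same way,
with one direction in place of two. This gives a word $w'$ accepted by $\D$ in
which $u_Au_{A'}$ occurs infinitely often. By Lemma~\ref{lem:key}(1), $\A$ accepts
$t_{w'}$. So $\A^\flat$ accepts $w'$, again a contradiction.
\end{proof}

\begin{theorem}\label{thm:rabinsize}
For every $k\geq1$ there is a Rabin tree automaton with $2k+8$ states and $k$
pairs all of whose complements have at least $2^{k!}$ states. Thus the worst-case
cost of complementing a Rabin tree automaton with $n$ states is
$2^{2^{\Theta(n\log n)}}$, even with at most $n$ pairs and letters. The same holds
for alternating Rabin word automata.
\end{theorem}
\begin{proof}
The lower bounds follow from Lemmas~\ref{lem:orders} and~\ref{lem:fool}, and the
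upper bounds from Lemma~\ref{lem:rabinupper}.
\end{proof}

\begin{theorem}\label{thm:generalsize}
Let $\F$ be a live condition over $C$, and let $n\geq|C|+8$. Let $c_\F(n)$ be the
number of states needed, in the worst case, to complement an $n$-state tree
automaton with condition $\F$. Then
\[
\mu(\F)\ \le\ \log_2c_\F(n)\ \le\ (n\,\mu(\F))^{O(1)},
\]
where the constant in the exponent is absolute.
\end{theorem}
\begin{proof}
Combine Lemmas~\ref{lem:generalupper}, \ref{lem:branches}, and~\ref{lem:fool}.
\end{proof}

A family of live conditions therefore admits complements with
$2^{(n+|C|)^{O(1)}}$ states exactly when its memory numbers are polynomial in
$|C|$. Theorem~\ref{thm:rabinsize} also settles two translations between word
automata.

\begin{cor}
For every $k\geq1$ there is an alternating Streett word automaton with $2k+8$
states and $k$ pairs such that every equivalent nondeterministic automaton has at
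least $2^{k!}$ states. Every weak alternating automaton for its language, or for
the complementary language, has at least $k!/2$ states.
\end{cor}
\begin{proof}
Dualize the alternating Rabin automaton of Theorem~\ref{thm:rabinsize}. A weak
alternating automaton with $N$ states can be dualized without adding states, and
has an equivalent B\"uchi automaton with at most $4^N$ states \cite{MH84}.
\end{proof}

The rank-based translation from alternating Rabin automata to weak automata
\cite{KV98} has $(nk)^{O(k)}$ states. When $k$ is linear in $n$, it is thus
optimal up to the constant in the exponent. In contrast, quasi-polynomially many
states are known to suffice for parity automata \cite{DJL19}.

\section{The Complexity of Containment}\label{sec:contain}

Large complements do not by themselves make containment hard. We now use the
constructions of Section~\ref{sec:memory} to check computations, which gives lower
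bounds for all algorithms. We follow the classical plan of accepting everything
except encodings of accepting computations \cite{MS72,VS85}.

We use three standard facts, for $s(n)=n\lceil\log n\rceil$ and for $s(n)=n^n$.
The class $\mathrm{NSPACE}(s)$ is closed under complement \cite{Imm88}. It contains
a language outside $\mathrm{NSPACE}(o(s))$. Finally,
$\mathrm{ASPACE}(s)=\mathrm{DTIME}(2^{O(s)})$ \cite{CKS81}, and so this class
contains a language outside $\mathrm{DTIME}(2^{o(s)})$.

\subsection{Computations as Trees}\label{sec:encode}

Fix a one-tape alternating Turing machine $M$. Constants in this section may
depend on $M$. Its states are existential, universal, accepting, or rejecting,
and a configuration of the first two kinds has a $0$-successor and a
$1$-successor. Consider an input of length at most $n$ on which $M$ stays within
$s$ cells. A configuration is a word in $\Gamma^s$, with the state recorded in the
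scanned cell. There are functions $f_0$ and $f_1$ such that $f_d$ gives each cell
of the $d$-successor from the old contents of that cell and its two neighbors.

We will specify an encoding $\row(\kappa)$ of each $\kappa\in\Gamma^s$. All rows
have the same length, and the symbols of $\kappa$ appear in $\row(\kappa)$ in
order, as letters used for no other purpose. Rows are separated by the
\emph{headers} $\init$, $\nxt_0$, and $\nxt_1$. As an argument of $f_d$, a header
stands for the missing neighbor at an end of the tape.

\begin{defi}\label{def:correct}
A tree is \emph{well formed} if the labels on each path from the root read
$h_0\,\row(\kappa_0)\,h_1\,\row(\kappa_1)\cdots$, where the $h_i$ are headers. It
is \emph{correct} if, in addition, $h_0=\init$ and every path satisfies the
following for all $i$.
\begin{enumerate}[(C1)]
\item If $h_i=\init$, then $\kappa_i$ is the initial configuration.
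\item The word $\kappa_i$ contains no rejecting state. If it contains an accepting
state, then $h_{i+1}=\init$. If it contains an existential state, then
$h_{i+1}\neq\init$. If it contains a universal state, then $h_{i+1}=\nxt_d$, where
$d$ is the direction in which the path enters that header.
\item If $h_{i+1}=\nxt_d$, then $\kappa_{i+1}$ results from applying $f_d$ at every
cell of $\kappa_i$.
\item Infinitely many headers are $\init$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:correct}
$M$ accepts its input iff there is a correct tree. If $M$ accepts and has no
universal states, there is a correct uniform tree.
\end{lem}
\begin{proof}
Given a finite accepting computation tree, write out its configurations, giving
siblings the same label except at the header after a universal configuration.
Restart after each leaf. The result is correct, and it is uniform if there are no
universal states.

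Conversely, start at the root of a correct tree and always move to child $0$,
except that both children are kept at the end of a row with a universal state.
Stop at the next $\init$. By (C1)--(C3), the rows read form a computation tree of
$M$ with accepting leaves. By (C4) and K\"onig's lemma, it is finite.
\end{proof}

In a well-formed tree, ordinary probes find exactly the violations of (C1) and
(C2). The probe for (C1) reads $\init$ and compares the tape symbols of the row
with the initial configuration, which takes $O(n)$ states. The probe for (C2)
stores a state of $M$ and the last direction taken, and reads on to the next
header. A two-state B\"uchi automaton $\B_\init$, with both states initial, accepts
the paths that have finitely many labels $\init$. It remains to choose the rows so
that well-formedness and (C3) can be checked with $O(n)$ states.

\subsection{B\"uchi Containment and Size-Change Termination}

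\begin{lem}\label{lem:buchired}
Suppose that $M$ uses at most $n\lceil\log n\rceil$ cells on inputs of length $n$.
From such an input one can compute, in logarithmic space, a B\"uchi automaton $\B$
over $\Sigma\times\{0,1\}$ with $O(n)$ states, where $\Sigma$ depends only on $M$,
such that:
\begin{enumerate}[\em(1)]
\item $\B$ accepts no path of a correct tree.
\item If $M$ does not accept, then $\B$ accepts some path of every tree.
\end{enumerate}
All states of $\B$ are initial, and its language is closed under adding prefixes.
If $M$ has no universal states, then $\B$ ignores directions.
\end{lem}
\begin{proof}
We may assume that $n$ is large. Let $\ell=\lfloor\log_{|\Gamma|}n\rfloor\geq2$,
and choose $m=O(n)$ with $s=m\ell\geq n\lceil\log n\rceil$. Let $\row(\kappa)$ be
$\kappa$ with every $\ell$-th symbol marked. A row then consists of $m$
\emph{blocks} of length $\ell$, and the set $V$ of possible blocks has at most $n$
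elements.

Two ordinary probes find violations of well-formedness. Both start at a header.
One counts letters modulo $\ell$ and looks for a misplaced or missing mark, or a
header inside a block. The other counts marks and looks for a header that does
not come directly after the $m$-th mark, or for a missing header there.

For (C3) we use a comparison probe over $V$. A \emph{window} is a block together
with the letter before it and the letter after it. The function $f_d$ maps each
window to a block. For every window $u$ and every $d$, the probe has an initial
state with entry value $f_d(u)$. It first checks that the input reads $u$, storing
only $d$ and the unread part of $u$. By counting marks, it skips the $m-1$ blocks
that follow the block of $u$. It then reads one more block, which is its exit
value. The header that it passes between the two blocks must be $\nxt_d$. Each of
the three phases takes $O(n)$ states. In a well-formed tree the two blocks occupy
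the same place in consecutive rows, so a disagreeing trace exists iff (C3) fails.

Let $\PP$ be the disjoint union of the probes for well-formedness and (C1)--(C3).
Let $\B$ be the disjoint union of $\B_\PP$ and $\B_\init$. A correct tree has no
disagreeing trace and satisfies (C4), which proves (1).

For (2), let $t$ be any tree. If some path has finitely many labels $\init$, then
$\B_\init$ accepts it. Otherwise every node has a descendant labeled $\init$. The
subtree at that descendant is not correct, by Lemma~\ref{lem:correct}, and so it
contains a disagreeing trace. By Lemma~\ref{lem:compare}, $\B_\PP$ accepts some
path of $t$.

The claims about initial states and prefixes follow from
Lemma~\ref{lem:compare}. Directions matter only in the clause of (C2) for
universal states.
\end{proof}

\begin{theorem}\label{thm:buchi}\
\begin{enumerate}[\em(1)]
\item For some fixed alphabet, neither universality nor non-universality of
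$n$-state B\"uchi word automata is decidable in nondeterministic space
$o(n\log n)$.
\item The same holds for SCT problems with one function, $n$ parameters, and a
fixed number of call sites.
\item For some fixed alphabet, the synthesis problem for $n$-state automata is
not decidable in time $2^{o(n\log n)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) If $M$ has no universal states, we may read $\B$ as an automaton over
$\Sigma$. Lemmas~\ref{lem:correct} and~\ref{lem:buchired}, applied to uniform
trees, show that it is universal iff $M$ does not accept. Apply this reduction to
a language in $\mathrm{NSPACE}(n\log n)\setminus\mathrm{NSPACE}(o(n\log n))$ and to
its complement.

(2) Let the parameters be the states of $\B$, and let the call sites be the
letters of $\Sigma$. The graph of $a$ has an arc from $q$ to $q'$ whenever $\B$ has
that transition on $a$. The arc is labeled $1$ iff $q'$ carries the B\"uchi color.
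Since all states are initial, a call sequence has a thread with infinitely many
$1$'s iff $\B$ accepts one of its suffixes. By closure under adding prefixes, this
holds iff $\B$ accepts the sequence. So the problem is terminating iff $\B$ is
universal.

(3) By the same two lemmas, an alternating machine accepts iff $\B$ is a positive
instance of synthesis. Apply this to a language in
$\mathrm{ASPACE}(n\log n)\setminus\mathrm{DTIME}(2^{o(n\log n)})$.
\end{proof}

All three bounds match Lemma~\ref{lem:buchiupper}. By part (2) of that lemma, the
advantage of reverse determinism observed in \cite{FV12} cannot be gained for
general problems by a cheap preprocessing step.

\begin{cor}
No logarithmic-space reduction maps SCT problems with $n$ parameters to
reverse-deterministic SCT problems with $o(n\log n)$ parameters per function.
\end{cor}

\subsection{Rabin Containment}

For Rabin automata we give every tape cell an address. A comparison probe checks
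that the addresses count upward, and a claiming probe checks that two distant
cells have the same address.

\begin{lem}\label{lem:rabinred}
Let $n\geq2$ be given in unary, together with an input of length at most $n$ on
which $M$ uses at most $n^n$ cells. One can compute, in logarithmic space, a Rabin
tree automaton $\A$ with $O(n)$ states, pairs, and letters, such that $\A$ rejects
every correct tree, and $\A$ is universal if $M$ does not accept.
\end{lem}
\begin{proof}
Use the Rabin condition with the $2n+1$ indices
$\xi_1,\ldots,\xi_n,\eta_0,\ldots,\eta_n$, and the key system of
Lemma~\ref{lem:orders}. Write $[i<j]$ for the word
$\code{\{g_i,b_j\}}={\lhd}\,g_i\,b_j\,{\rhd}$. For $1\le j\le n$ and $0\le v<n$,
let
\[
D_j(v)=[\eta_v<\xi_j]\,[\xi_j<\eta_{v+1}].
\]
Number the $s=n^n$ cells from $0$. A cell whose number has the base-$n$ digits
$v_1\cdots v_n$, most significant first, and whose content is $\gamma\in\Gamma$,
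is written
\[
[\eta_0<\eta_1]\,[\eta_1<\eta_2]\cdots[\eta_{n-1}<\eta_n]\ \
D_1(v_1)\cdots D_n(v_n)\ \ \gamma .
\]
The part before $\gamma$ is its \emph{address}. A row lists the cells in order.

\medskip\noindent\textbf{Checking well-formedness.}
A path that starts with a header has the required form iff the following four
conditions hold.
\begin{enumerate}[(i)]
\item It is a sequence of headers and cells with no two headers adjacent, where
for now the two indices of $\eta$ in a digit may be arbitrary.
\item In each digit, the second of these indices exceeds the first by one.
\item A cell that follows a header has all digits $0$. A cell is followed by a
header iff all its digits are $n-1$.
\item Adjacent cells have consecutive numbers.
\end{enumerate}
Each of (i)--(iii) is checked, assuming the earlier ones, by its own ordinary
probe that starts at a header. The probe for (i) stores the position within the
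cell. The probe for (ii) stores one index. The probe for (iii) stores a constant
number of flags.

For (iv) we use a comparison probe over $\{0,\ldots,n-1\}$. It guesses a digit $v$
and a carry $c\in\{0,1\}$, and its entry value is $(v+c)\bmod n$. It reads
$g_{\eta_v}b_{\xi_j}$ for some $j$, forgets $v$, and stores $j$. It checks that
$c=1$ iff all later digits of this cell are $n-1$. It then moves into the adjacent
cell, reads on to $g_{\xi_j}b_{\eta_{v'+1}}$, and exits with value $v'$. Given
(i)--(iii), a disagreeing trace exists iff (iv) fails.

Each of these probes has $O(n)$ states. Let $\PP_1$ be their disjoint union with
the probes for (C1) and (C2).

\medskip\noindent\textbf{Checking (C3).}
The claiming probe $\PP_2$ starts at the letter just before a cell. It claims at
every $\lhd$ in the address of that cell, and stores the contents of the cell and
its two neighbors. It proceeds to the end of the row, where it must read a header
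$\nxt_d$. It picks any cell in the following row and claims at every $\lhd$ in
that address. It accepts if the content of this cell differs from $f_d$ of the
stored triple. This takes a constant number of states.

In a well-formed tree all paths have the same addresses at the same depths, so
every node labeled $\lhd$ spells a set. Consider a trace of $\PP_2$ in such a
tree. If its two cells have the same digits $v_1\cdots v_n$, then it is supported
by any order that has $\eta_0<\cdots<\eta_n$ and places each $\xi_j$ between
$\eta_{v_j}$ and $\eta_{v_j+1}$. Suppose instead that the cells have digits $v<v'$
in some position $j$. Then the claims of the trace contain the cycle
\[
\xi_j<\eta_{v+1}<\cdots<\eta_{v'}<\xi_j .
\]
Every linear order reverses a step of this cycle, so every key refutes the trace.
Hence a well-formed tree that violates (C3) has a supported trace, while in a
correct tree every key refutes every trace.

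\medskip\noindent\textbf{The automaton.}
Let $\A$ be the disjoint union of $\A_{\PP_2}$, $\exists\B_{\PP_1}$, and
$\exists\B_\init$. One more Rabin pair serves for the two B\"uchi components. By
Lemmas~\ref{lem:key}(2) and~\ref{lem:compare}, and by (C4), all three components
reject a correct tree.

Suppose that $M$ does not accept, and let $t$ be a tree that $\exists\B_\init$
rejects. Every node of $t$ has a descendant labeled $\init$, and the subtree there
is not correct. That subtree contains a disagreeing trace of $\PP_1$, or else it
is well formed and contains a supported trace of $\PP_2$. By
Lemma~\ref{lem:dense}, the starting nodes of one of these two kinds of trace are
somewhere dense. By Lemma~\ref{lem:compare} or Lemma~\ref{lem:key}(1), $\A$
accepts $t$.
\end{proof}

\begin{theorem}\label{thm:rabincontain}
Universality, containment, and equivalence are
\begin{enumerate}[\em(1)]
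\item 2EXPTIME-complete for nondeterministic Rabin tree automata, and
\item EXPSPACE-complete for alternating Rabin word automata.
\end{enumerate}
For automata with $n$ states and at most $n$ pairs and letters, the problems in
{\em(1)} are decidable in time $2^{2^{O(n\log n)}}$ but not
$2^{2^{o(n\log n)}}$. Those in {\em(2)} are decidable in space $2^{O(n\log n)}$ but
not $2^{o(n\log n)}$.
\end{theorem}
\begin{proof}
The upper bounds are Lemma~\ref{lem:rabinupper}, and universality is a special
case of the other two problems. By Lemmas~\ref{lem:correct}
and~\ref{lem:rabinred}, $\A$ is universal iff $M$ does not accept.

Every language in 2EXPTIME is accepted by an alternating machine in exponential
space \cite{CKS81}. For such a machine we can take $n$ polynomial in the length of
the input, which proves hardness. For the time bound, let $n$ be the length of the
input and use a language in
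$\mathrm{ASPACE}(n^n)\setminus\mathrm{DTIME}(2^{o(n^n)})$. As $\A$ has $O(n)$
states, pairs, and letters, an algorithm running in time $2^{2^{o(n\log n)}}$
would decide this language in time $2^{o(n^n)}$.

If $M$ accepts and has no universal states, then some correct tree is uniform. So
for such machines $\A^\flat$ is universal iff $M$ does not accept. Part (2) follows
in the same way, using EXPSPACE and $\mathrm{NSPACE}(n^n)$.
\end{proof}

By duality, emptiness of alternating Streett word automata is EXPSPACE-complete as
well.

\section{Conclusion}

We have shown that Rabin tree automata are exponentially harder to complement and
to compare than B\"uchi, parity, or Streett tree automata. The cause is the memory
needed to dispute acceptance. By Theorem~\ref{thm:generalsize}, this memory
determines the cost of complementation for every live condition, up to a
polynomial in the exponent. For B\"uchi word automata and size-change termination,
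the rank-based construction uses an optimal amount of nondeterministic space, and
reverse determinism provably lowers the complexity.

We have not proved a lower bound on the deterministic time needed for B\"uchi
containment on words. A superpolynomial bound would separate P from PSPACE. On
the other hand, an algorithm with running time $2^{o(n\log n)}$ on fixed alphabets
would separate NL from P, by an argument familiar from automata intersection
\cite{Weh14}. By Lemma~\ref{lem:buchired}, such an algorithm would place
$\mathrm{NSPACE}(n\log n)$ inside $\mathrm{DTIME}(2^{o(n\log n)})$, whereas
$\mathrm{NL}=\mathrm{P}$ would make that class equal to
$\mathrm{DTIME}(2^{O(n\log n)})$.

Two questions remain. The first is the exact polynomial in
Theorem~\ref{thm:generalsize}. The second is whether some restriction on the
transitions of a Rabin tree automaton, in the spirit of reverse determinism,
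removes the second exponential while preserving expressive power.

\end{document}
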